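\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\pf}{\noindent {\bf Proof:}\ }
\newcommand{\fp}{\hspace{\fill} $\Box$ \par \bigskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\ord}{\mathrm{ord}\,}

\title{The Least Mahler Measure of Polynomials Quadratic in One Variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest known limit point of Mahler measures is Boyd's number $1.255433\ldots$, the measure of
\[ P_0(x,y)=(1+x)y^2+(1+x+x^2)y+x+x^2. \]
We prove that this is the least measure greater than~$1$ among irreducible integer polynomials, in any number of variables, that have degree one or two in some variable. The other degrees and the number of terms are unrestricted. The minimum is isolated, and it is attained only by monomial substitutions in~$P_0$. Thus Lehmer's problem has a sharp solution in this class, reciprocal polynomials included, and the least positive logarithmic measure is $L'(E,0)$ for an elliptic curve $E$ of conductor~$14$. The proof combines coefficient inequalities for bounded analytic functions with a Schwarz lemma on the curve defined by the polynomial.
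\end{abstract}

\section{Introduction}

This paper determines how small the logarithmic Mahler measure $m(P)$ can be when $P$ is at most quadratic in one of its variables. Three evaluations show what is at stake. In them $E_N$ is an elliptic curve of conductor~$N$, the function $D$ is the Bloch--Wigner dilogarithm, and $\omega=e^{2\pi i/3}$.
\begin{eqnarray}
m\big((1+x)y^2+(1+x+x^2)y+x+x^2\big) &=& L'(E_{14},0)\ =\ 0.22748\ldots \label{exone}\\
m\big(y^2+(1+x+x^2)y+x^2\big) &=& L'(E_{15},0)\ =\ 0.25133\ldots \label{extwo}\\
m(1+x+y) &=& \tfrac{3}{2\pi}D(\omega)\ =\ 0.32306\ldots \label{exthree}
\end{eqnarray}
These are theorems of Mellit~\cite{Mel}, Rogers and Zudilin~\cite{RZ}, and Smyth~\cite{Sm2}, respectively. We call the first polynomial~$P_0$. We will show that no irreducible integer polynomial of degree one or two in some variable has a smaller positive logarithmic measure, and we will find every case of equality (Theorem~\ref{main}).

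We first fix our terms. For a nonzero Laurent polynomial~$P$, the number $m(P)$ is the mean of $\log|P|$ over the unit torus, and $M(P)=e^{m(P)}$. A \textit{unit} will mean a Laurent monomial with coefficient~$\pm1$. We call $P$ \textit{reciprocal} if inverting all the variables multiplies it by a unit. Lehmer's problem asks whether the values $M(P)>1$ taken on integer polynomials are bounded away from~$1$. Polynomials in several variables enter through the theorem of Boyd~\cite{Bo1} and Lawton~\cite{Law}, which states that
\begin{equation} m\big(P(t^{r_1},\ldots,t^{r_d})\big)\longrightarrow m(P) \label{lawton}\end{equation}
as the length of the shortest nonzero integer vector orthogonal to $(r_1,\ldots,r_d)$ tends to infinity.

Boyd~\cite{Bo1} singled out the measures in (\ref{exone}) and~(\ref{extwo}) as the smallest limit points he could find. His study of the range of~$M$ also prompted the search for explicit formulas, which led to elliptic curves in~\cite{Bo2} and to Bloch groups in Vandervelde's work~\cite{Van} on parametrizable polynomials. Boyd and Mossinghoff~\cite{BM} later listed 48 irreducible polynomials in two variables with $1<M(P)<1.37$, and the list has since been extended~\cite{SEMR}. No entry improves on $M(P_0)=1.255433\ldots$.

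Lower bounds have been harder to come by. Smyth~\cite{Sm1} proved that a nonreciprocal $P\in\Z[x]$ satisfies
\begin{equation} M(P)\ge M(x^3-x-1)=1.3247\ldots, \label{smyth}\end{equation}
but the polynomials in (\ref{exone}) and~(\ref{extwo}) are reciprocal. The bounds of Amoroso and David~\cite{AD} for hypersurfaces weaken as the degree grows, and those in terms of length or number of terms (see~\cite{Sm3}) weaken as these grow. To our knowledge the minimum had not been determined even among polynomials quadratic in~$y$. We settle that case. Whether $P_0$ remains extremal when every degree is allowed to exceed two is not decided here.

Smyth's proof applies coefficient inequalities for bounded analytic functions to the integer series $P(x)/x^{\deg P}P(1/x)$, following an idea of Salem and Siegel. We borrow this strategy. For a reciprocal polynomial that series is constant, so we use instead the expansion at $x=0$ of a root~$y(x)$. A root has branch points in the unit disc, and we deal with them in two ways. If the root departs early from its leading monomial, we work with symmetric functions of the two roots. If it departs late, we work on the curve itself.

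\section{Analytic Tools}

In this section we attach several analytic functions to a polynomial of small measure. For $f$ holomorphic on the open unit disc, let $[f]_j$ be the coefficient of~$x^j$, and put
\[ \|f\|^2=\sum_{i\ge0}|[f]_i|^2, \qquad \|f\|_{<j}^2=\sum_{i<j}|[f]_i|^2, \qquad \|f\|_\infty=\sup|f|. \]
We call $f$ a \textit{Schur function} if $\|f\|_\infty\le1$, in which case $\|f\|\le1$ as well. Four classical facts will be used, with $j\ge1$.
\begin{enumerate}
\item[(F1)] (Carath\'eodory) If $\re f\ge0$, then $|[f]_j|\le2\,\re f(0)$.
\item[(F2)] (Wiener) If $f$ is a Schur function, then $|[f]_j|\le1-|f(0)|^2$.
\item[(F3)] We have $|[fg]_j|\le\|f\|_{<j+1}\|g\|$. If $f(0)=0$, then $|[f^2g]_j|\le\|g\|_\infty\|f\|_{<j}^2$.
\item[(F4)] (Littlewood) Let $f$ be a Schur function with $f(0)\in[0,1)$, and let $F(z)=\sum F_iz^i$ be holomorphic on the closed disc with real coefficients. Then $\|F\circ f\|^2\le\sum_{i,l}F_iF_l\,f(0)^{|i-l|}$.
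\end{enumerate}
Here (F3) follows from the Cauchy--Schwarz inequality and $\|fg\|_{<j}\le\|g\|_\infty\|f\|_{<j}$. The sum in (F4) is the Poisson integral of $|F|^2$ at~$f(0)$.

Throughout the paper we fix the constants
\[ c=0.7965, \qquad L=\frac1{1-c}=4.91400\ldots, \qquad \tau=\frac{1-c}2=0.10175. \]
Note that $1/c=1.255492\ldots$ is slightly larger than~$M(P_0)$. We say that a polynomial is \textit{small} if $M(P)<1/c$ and it has the form
\begin{equation} P(x,y)=A(x)\big(y^2-R(x)y+w\big), \qquad w=\varepsilon x^n, \label{form}\end{equation}
where $A$ and $AR$ lie in $\Z[x]$, $A(0)=1$, $\varepsilon=\pm1$, $n\ge0$, and $R(0)>0$ if $n\ge1$. In particular $R\in\Z[[x]]$. Irreducibility is not required. The general case will be reduced to this one in Section~\ref{green}.

\begin{prop} \label{scale}
Let $P$ be small. There is a function $a$, holomorphic on the unit disc with real coefficients, such that $a(0)=c$, $|a|<1$, the product $b=aR$ is holomorphic, and both roots of $X^2-bX+a^2w$ have modulus less than~$1$ throughout the disc.
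\end{prop}

\pf Let $\Lambda(x)$ be the larger modulus of the two roots of $y^2-Ry+w$. On the unit circle their product has modulus~$1$. Hence $\Lambda\ge1$ there, and by Jensen's formula $m(P)$ is the mean of $\log(|A|\Lambda)$. Let $O$ be the outer function with boundary modulus $|A|\Lambda$ and $O(0)=M(P)$. Its coefficients are real.

The function $\log(|A|\Lambda)$ is subharmonic in the plane, since $|A|\Lambda$ is the larger modulus of the roots of the monic polynomial $X^2-ARX+A^2w$. It is therefore at most its Poisson integral $\log|O|$ in the disc. In the same way $|A|\le|O|$. Now take $a=cM(P)A/O$, and recall that $cM(P)<1$. \fp

Setting $x=0$ gives $\Lambda(0)<1/c$. If $n\ge1$ this forces $R(0)=1$. If $n=0$ it forces $y^2-R(0)y+w$ to be one of $y^2\pm1$, $y^2\pm y+1$, or $(y\pm1)^2$.

Let $\alpha_1,\alpha_2$ be the two roots in Proposition~\ref{scale}, and define
\begin{equation}
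h=\frac12\sum_{i=1}^2\frac{1+\alpha_i}{1-\alpha_i}=\frac{1-a^2w}{1-b+a^2w}, \qquad
\tilde h=\frac{1-a^2w}{(1-a)(1-aw)}. \label{defh}
\end{equation}
The second function is obtained from the first by replacing $\alpha_1,\alpha_2$ with $a,aw$. Both are holomorphic and have positive real part. (Up to a M\"obius transformation, this symmetric expression is one of the functions used by Agler and Young~\cite{AY} to study the symmetrized bidisc.) If we write $Q=R-1-w$, then subtracting $1/h$ from $1/\tilde h$ yields
\begin{equation} h-\tilde h=\frac{h\tilde h\,aQ}{1-a^2w}. \label{diffh}\end{equation}
The series $Q$ has integer coefficients. Our plan is to show that its first nonzero term is nearly always too large for the left side of~(\ref{diffh}).

\section{Applying the Coefficient Inequalities}

We start with the case in which the two roots have the same order at $x=0$.

\begin{prop} \label{nzero}
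If $P$ is small and $n=0$, then $R$ is constant.
\end{prop}

\pf Suppose that $R=R(0)+ex^k+\cdots$, where $k\ge1$ and $e$ is a nonzero integer. Let $\zeta_1,\zeta_2$ be the roots of $y^2-R(0)y+w$.

If $\zeta_1=\zeta_2$, we may change the sign of~$y$ so that $R(0)=2$ and $w=1$. Then $h(0)=\tilde h(0)=(1+c)/(1-c)$, and (\ref{diffh}) gives $[h-\tilde h]_k=e\,h(0)\,c/(1-c)^2$. By (F1) this has modulus at most $4h(0)$, which is impossible because $c/(1-c)^2>19$.

If $\zeta_1\ne\zeta_2$, then $\vartheta=\zeta_2/\zeta_1$ is $-1$ or a primitive cube root of unity, so $|1-c\vartheta|^2\ge1+c+c^2$. Put $\Theta(z)=(1+z)/(1-z)$ and
\[ F_1=\Theta(\alpha_1/\zeta_1)+\Theta(\alpha_2/\zeta_1)+\Theta(a\bar\vartheta), \qquad
F_2=\Theta(\alpha_1/\zeta_2)+\Theta(\alpha_2/\zeta_2)+\Theta(a\vartheta). \]
These functions are holomorphic with positive real part, and
\[ \re F_i(0)\le\frac{1+c}{1-c}+\frac{2(1-c^2)}{1+c+c^2}<9.13. \]
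Thus $|[F_1-F_2]_k|<36.6$ by (F1). Near the origin, however, $\alpha_1\equiv a\zeta_1(1+\kappa x^k)$ and $\alpha_2\equiv a\zeta_2(1-\kappa x^k)$ modulo~$x^{k+1}$, where $\kappa=e/(\zeta_1-\zeta_2)$. With $\kappa$ replaced by zero, both functions would equal $\Theta(a)+\Theta(a\vartheta)+\Theta(a\bar\vartheta)$. Since $|2\kappa|\ge1$, it follows that
\[ |[F_1-F_2]_k|=|2\kappa|\,\Big|c\Theta'(c)-\re\big(c\vartheta\Theta'(c\vartheta)\big)\Big|
\ge\frac{2c}{(1-c)^2}-\frac{2c}{1+c+c^2}>37.8, \]
a contradiction. \fp

For Propositions \ref{gaps}--\ref{late} we assume that $P$ is small, $n\ge1$, and $Q\ne0$. We write
\[ Q=ex^k+\cdots, \qquad e\in\Z\smallsetminus\{0\},\quad k\ge1. \]
Everything will depend on the ratio~$k/n$. We split $\tilde h$ as $H+J$, where
\[ H=\frac1{1-a}, \qquad J=\frac{aw}{1-aw}=aw+a^2w^2+\cdots, \]
and we put $\gamma=[J]_k$. As $h(0)=\tilde h(0)=H(0)=L$, equation~(\ref{diffh}) gives
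\[ [h]_k-[H]_k-\gamma=eL(L-1). \]
Applying (F1) to $h$, $H-\frac12$, and $J+\frac12$ bounds the three terms on the left by $2L$, $2L-1$, and~$1$. Hence $|e|(L-1)\le4$, so $e=\pm1$. Using only the first two bounds, we find that
\begin{equation} -e\gamma\ \ge\ L^2-5L+1\ >\ 0.577. \label{gamma}\end{equation}

For finer information we pass to the Schur functions
\[ S=\frac{h-L}{h+L}, \qquad \tilde S=\frac{\tilde h-L}{\tilde h+L}, \qquad V=\frac{H-L}{H+L}, \qquad t=\frac{a-c}{1-ca}. \]
All four have real coefficients and vanish at the origin. Direct substitution shows that
\begin{gather}
a-c=V(2-c-a), \qquad V=\frac{(1-\tau)t}{1-\tau t}, \qquad 1-\tilde S=\frac{1-V}{1+\tau(1-V)J}, \label{ident}\\
S-\tilde S=\frac L2\cdot\frac{(1+S)(1+\tilde S)\,aQ}{1-a^2w}=e\,\frac{L-1}2\,x^k+\cdots. \label{diffS}
\end{gather}
Here $(L-1)/2=1.95700\ldots$. So $S$ and $\tilde S$ agree below degree~$k$, and one of them has a $k^{\mathrm{th}}$ coefficient of modulus at least $0.9785$. Therefore
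\begin{equation} \|S\|_{<k}\le\sqrt{1-0.9785^2}<0.207. \label{low}\end{equation}
Finally, expanding the last identity in~(\ref{ident}) gives
\begin{equation} \tilde S\equiv V+\tau(1-V)^2aw+\tau(1-\tau)c^2w^2 \pmod{x^{2n+1}}. \label{expand}\end{equation}
In particular $\tilde S\equiv V+\tau cw$ modulo~$x^{n+1}$.

\begin{prop} \label{gaps}
If $k<3n$, then either $k=n$ and $e=-\varepsilon$, or $k=2n$ and $e=-1$.
\end{prop}

\pf We test each range against~(\ref{gamma}), using $|[a]_j|\le1-c^2<0.366$ for $j\ge1$. If $k<n$ then $\gamma=0$, and if $n<k<2n$ then $|\gamma|=|[a]_{k-n}|<0.366$. Both ranges are excluded. If $k=n$ then $\gamma=\varepsilon c$, and if $k=2n$ then $\gamma=c^2+\varepsilon[a]_n>0$. This gives the stated signs.

Suppose that $2n<k<3n$, and put $j=k-2n$. Then $\gamma=\varepsilon[a]_{k-n}+[a^2]_j$. By~(\ref{ident}),
\[ a^2-c^2=V\cdot\big(c(2-c)+2(1-c)a-a^2\big). \]
According to (F4), the squared norm of the second factor is less than $0.842$. Since $j<n$ and $V\equiv S$ modulo~$x^n$, we get $|[a^2]_j|<0.207\sqrt{0.842}<0.19$ from (F3) and~(\ref{low}). Thus $|\gamma|<0.556$, again contradicting~(\ref{gamma}). \fp

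To exclude $k=2n$ we must use the integrality of later coefficients of~$Q$.

\begin{prop} \label{double}
We have $k\ne2n$.
\end{prop}

\pf Suppose that $k=2n$, so that $e=-1$. Put $\delta=\|V\|_{<n}=\|S\|_{<n}$ and $\nu=\varepsilon[V]_n$. Then $\varepsilon[S]_n=\nu+\tau c$. By (F4) and~(\ref{ident}) we have $\|V\|^2\le(1-\tau)/(1+\tau)<0.903^2$. The inequality $\sqrt{N^2-s}\le N-s/(2N)$ now gives
\[ [V]_k\le0.903-0.55(\delta^2+\nu^2), \qquad -[S]_k\le1-\tfrac12\big(\delta^2+(\nu+\tau c)^2\big). \]
Two applications of the first identity in~(\ref{ident}) show that
\[ (1-V)^2a=c-(4c-2)V+V^2(4a-6+3c). \]
Since $\tau(10-3c)<0.775$ and $\tau(1-\tau)c^2<0.058$, it follows from (\ref{expand}) and (F3) that
\[ [\tilde S]_k\le[V]_k-\tau(4c-2)\nu+0.775\,\delta^2+0.058. \]
But $[\tilde S]_k-[S]_k>1.957$ by~(\ref{diffS}). Combining these estimates, we obtain
\[ 0.275\,\delta^2+1.05\,\nu^2+\tau(5c-2)\nu+\tfrac12\tau^2c^2\le0.004. \]
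Completing the square in $\nu$ yields
\begin{equation} -0.196<\nu<0.004, \qquad \delta^2<0.038. \label{nu}\end{equation}

Now consider the Schur function $W=(\tilde S-S)/(2x^k)$. Since $W(0)>0.9785$, fact (F2) bounds every nonconstant coefficient of $W/W(0)$ by $0.044$. On the other hand, we can compute this series modulo~$x^{n+1}$ from~(\ref{diffS}), using $S\equiv\tilde S\equiv V+\tau cw$ and $(1+V)a=c+(2-c)V$. The result is
\[ \frac W{W(0)}\equiv-\frac Q{x^k}\,\Phi \pmod{x^{n+1}}, \qquad \Phi=1+\frac2cV+\frac{2-c}cV^2+cw. \]
By (F3) and~(\ref{nu}), we have $|[\Phi]_j|<0.55$ for $0<j<n$, while $0.24<\varepsilon[\Phi]_n<0.87$.

Let $j$ be the least index with $0<j<n$ at which $-Q/x^k$ has a nonzero coefficient, and let $j=n$ if there is none. Then $[W/W(0)]_j=N+[\Phi]_j$ for an integer~$N$, which is nonzero if $j<n$. In either case this coefficient exceeds $0.13$ in modulus, a contradiction. \fp

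The remaining case $k=n$ does occur. Here the inequalities are so close to equalities that they determine $R$ completely.

\begin{prop} \label{equal}
If $k=n$, then $R=(1+w+w^2)/(1+w)$.
\end{prop}

\pf We first show that $\xi=S+w$ and $\eta=t-w$ have small norm. Since $e=-\varepsilon$, equations (\ref{diffS}) and~(\ref{expand}) give
\[ \varepsilon[V]_n-\varepsilon[S]_n=\tfrac12(L-1)-\tau c>1.87595. \]
By~(\ref{ident}), $V=(1-\tau)t+\tau tV$ and $\|V/t\|_\infty\le1$. Hence $|[tV]_n|\le\|t\|^2_{<n}\le1-[t]_n^2\le2(1-\varepsilon[t]_n)$, so that
\[ \varepsilon[V]_n\le1-\tau-(1-3\tau)(1-\varepsilon[t]_n). \]
We deduce that $(1+\varepsilon[S]_n)+(1-3\tau)(1-\varepsilon[t]_n)<0.0223$. As $\|\xi\|^2\le2(1+\varepsilon[S]_n)$ and $\|\eta\|^2\le2(1-\varepsilon[t]_n)$, we arrive at
\begin{equation} \|\xi\|^2+0.694\,\|\eta\|^2<0.0446. \label{close}\end{equation}

Next define
\[ Z=(1+S)(1+ct)^2\,a\,\big((1+w)R-(1+w+w^2)\big). \]
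The last factor lies in $\Z[[x]]$. Unless it vanishes, the first nonzero coefficient of~$Z$ is therefore at least $c$ in modulus. We will show that every coefficient is smaller than this.

Solving (\ref{defh}) for $b=aR$ gives $b=1+a^2w-(1-c)(1-a^2w)(1-S)/(1+S)$. Together with $a=(c+t)/(1+ct)$, this expresses $Z$ as the polynomial $(1+S)G_1-(1-S)G_2$, where
\begin{eqnarray*}
G_1 &=& (1+w)\big((1+ct)^2+w(c+t)^2\big)-(1+w+w^2)(c+t)(1+ct),\\
G_2 &=& (1-c)(1+w)\big((1+ct)^2-w(c+t)^2\big).
\end{eqnarray*}
Expanding about $t=w$ and $S=-w$, we find that
\[ Z=Z_0+Z_1\xi+Z_2\eta+Z_3\xi\eta+(Z_4+Z_5S)\eta^2, \]
where the $Z_i$ are polynomials in~$w$. Their coefficients, rounded to three places, are listed below. Blank entries are exactly zero.
\[ \begin{array}{c|rrrrr}
 & 1 & w & w^2 & w^3 & w^4\\ \hline
Z_0 & & -0.009 & 0.032 & -0.032 & 0.009\\
Z_1 & 0.407 & 1.195 & 1.227 & 0.398 & \\
Z_2 & -0.366 & 0.686 & 0.622 & -0.347 & \\
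Z_3 & 0.283 & 1.486 & 1.161 & & \\
Z_4 & -0.291 & 0.912 & 0.407 & & \\
Z_5 & -0.033 & 0.764 & & &
\end{array} \]
Allowing for the rounding, we have $\|Z_1\|<1.81$, $\|Z_2\|<1.06$, $\|Z_3\|_\infty<2.94$, and $\|Z_4+Z_5S\|_\infty<2.42$. Hence (F3) gives, for every~$j$,
\[ |[Z]_j|\le0.033+\big(1.81\|\xi\|+1.06\|\eta\|\big)+2.94\|\xi\|\|\eta\|+2.42\|\eta\|^2. \]
By~(\ref{close}) and the Cauchy--Schwarz inequality, the term in parentheses is less than $0.468$. Also $\|\xi\|\|\eta\|<0.0268$ and $\|\eta\|^2<0.0643$. The total is less than $0.74<c$, so $Z=0$. \fp

\section{Green's Functions and the Main Result}

When $k$ is large compared with~$n$, many powers of $a$ contribute to~$\gamma$ and the preceding estimates lose their force. We therefore leave the $x$-disc for the curve, on which $y$ is single-valued. The interaction of its two sheets will be measured by one value of a Green's function.

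\begin{prop} \label{late}
We have $k<3n$.
\end{prop}

\pf Let $\Omega$ be the part lying over $|x|<1$ of the smooth complete curve defined by $y^2-Ry+w=0$. It is a branched double cover of the disc, possibly disconnected. Let $\sigma$ interchange the sheets, so that $y\circ\sigma=w/y$. Two distinct points $p_1,p_2$ lie over $x=0$. Since $(y-1)(y-w)=Qy$, we may label them so that
\[ y=1+ex^k+\cdots\ \mbox{ at }p_1, \qquad y=\varepsilon x^n+\cdots\ \mbox{ at }p_2. \]
Let $g$ be the Green's function of~$\Omega$, taken to be zero between different components. It is invariant under~$\sigma$, and
\begin{equation} g(\cdot,p_1)+g(\cdot,p_2)=-\log|x|. \label{gsum}\end{equation}
Put $G=g(p_1,p_2)\ge0$.

Write $\mathcal H[f]$ for the harmonic extension of boundary values~$f$, and define
\[ U=\mathcal H\big[\log^+|y|\big]+\sum_{y(q)=\infty}g(\cdot,q), \]
where points of $\Omega$ are counted with multiplicity. The finitely many logarithmic singularities on the boundary are integrable. The Poisson--Jensen formula gives
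\begin{equation}
U-\log|y|=\mathcal H\big[\log^+|1/y|\big]+\sum_{y(q)=0}g(\cdot,q)=U\circ\sigma+n\,g(\cdot,p_2). \label{PJ}
\end{equation}
For the second equality, note that $|y\circ\sigma|=|1/y|$ on the boundary, and that the poles of $y\circ\sigma$ are the zeros of $y$ other than~$p_2$.

The sum $U+U\circ\sigma$ is a function of~$x$. It equals the Poisson integral of $\log\Lambda$ plus the Green's potential of the poles of $R$ in the disc. These poles are among the zeros of~$A$, so Jensen's formula shows that $U(p_1)+U(p_2)\le m(P)<-\log c$. We add a positive constant to $U$ to make this sum equal $-\log c$, which preserves the equality of the two ends of~(\ref{PJ}). The numbers $c_i=\exp(-U(p_i))$ then lie in $(0,1)$, and evaluating (\ref{PJ}) at $p_1$ gives
\begin{equation} c_1c_2=c, \qquad c_1=c_2\exp(-nG). \label{cc}\end{equation}

For $i=1$ or~$2$, let $\pi$ be a universal covering map from the disc to the component of~$p_i$, with $\pi(0)=p_i$. As $U$ is harmonic apart from logarithmic poles of integer weight, there is a holomorphic function $\beta$ with $|\beta|=\exp(-U\circ\pi)$ and $\beta(0)=c_i$. Both $\beta$ and $\alpha=(y\circ\pi)\beta$ are Schur functions, by~(\ref{PJ}). For $0<s<1$, so is
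\[ T=\frac12\left(\frac{\alpha-s}{1-s\alpha}-\frac{\beta-s}{1-s\beta}\right)=\frac{(1-s^2)(\alpha-\beta)}{2(1-s\alpha)(1-s\beta)}. \]
This function vanishes to order $k$ at each point above~$p_1$. Since $g(\pi(\cdot),p_1)$ is the sum of the Green's functions of the disc at those points, the Schwarz lemma yields
\begin{equation} |T|\le\exp\big(-k\,g(\pi(\cdot),p_1)\big). \label{schwarz}\end{equation}

Define $r\in(0,1)$ by $c_2=2r/(1+r^2)$. Taking $i=2$ and $s=r$, we have $\alpha(0)=0$ and $|T(0)|=r$. Taking $i=1$ and $s=c_1$, we have $|T|\sim c_1|x|^k/(2(1-c_1^2))$ near the origin. In view of~(\ref{gsum}), the two instances of~(\ref{schwarz}) give
\begin{equation} r\ \le\ \exp(-kG)\ \le\ 2\left(\frac1{c_1}-c_1\right). \label{squeeze}\end{equation}
Substituting $c_1=c(1+r^2)/(2r)$ in the outer inequality leads to
\[ (1+c)r^4-\left(\frac4c-1-2c\right)r^2+c\le0. \]
The left side is positive for $r^2\le0.55$. Hence $r>0.74$ and $c_2>0.95$.

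If $k\ge3n$, then (\ref{cc}) and~(\ref{squeeze}) give $c_1\ge c_2r^{1/3}>0.855$. But then $2(1/c_1-c_1)<0.63<r$, contrary to~(\ref{squeeze}). \fp

We can now state our main result.

\begin{thm} \label{main}
Let $P\in\Z[x_1,\ldots,x_d,y]$ be irreducible and of degree one or two in~$y$. If $1<M(P)\le1.25549$, then
\[ P=u_0\,P_0(u_1,u_2y) \]
for units $u_0,u_1,u_2$ in the variables $x_1,\ldots,x_d$, with $u_1$ nonconstant. Consequently, every irreducible integer polynomial of degree one or two in some variable satisfies exactly one of
\[ M(P)=1, \qquad M(P)=M(P_0)=1.255433\ldots, \qquad M(P)>1.25549. \]
\end{thm}

We record two consequences before giving the proof. A polygon has \textit{lattice width} at most two if a monomial change of variables places it in a horizontal strip of height two. Such a change preserves Mahler measure, so we obtain the following.

\begin{cor}
Let $P\in\Z[x,y]$ be irreducible, with a two-dimensional Newton polygon of lattice width at most two. Then $m(P)=0$ or $m(P)\ge L'(E_{14},0)$.
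\end{cor}

Applying the theorem to each irreducible factor of $Ay^2+By+C$, and then using~(\ref{lawton}), gives a statement about limit points.

\begin{cor}
Let $A,B,C\in\Z[x]$ have no common factor. Then $\lim_{N\to\infty}M(Ax^{2N}+Bx^N+C)$ is either~$1$ or at least~$M(P_0)$.
\end{cor}

It remains to prove the theorem.

\medskip
\pf We use the substitution $x_i=x^{N^{i-1}}$. For large $N$ it keeps any given finite set of monomials distinct and orders them lexicographically. By (\ref{lawton}) and~(\ref{smyth}), it follows that an integer polynomial in any number of variables is reciprocal if its measure is less than $1.32$. This applies to~$P$, and also to its leading coefficient $A$ in~$y$, because $M(A)\le M(P)$. Since $P\ne\pm y$, the constant coefficient of $P$ in $y$ is nonzero, and so it equals $uA$ for a unit~$u$. If $P$ were linear in~$y$, irreducibility would make $A$ a unit and give $M(P)=1$. Hence
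\[ P=A\,(y^2-\rho y+u), \]
where $A\rho$ is a polynomial. We claim that one of the identities
\begin{equation} \rho^2=\kappa u, \qquad \rho=v(1+w), \qquad \rho=v\,\frac{1+w+w^2}{1+w} \label{three}\end{equation}
holds. In the first, $\kappa\in\{0,1,4\}$. In the other two, $v$ is the quotient of the lexicographically lowest terms of $A\rho$ and~$A$, this quotient is a unit, and $w=u/v^2$ is nonconstant.

We first prove the claim for $d=1$, assuming only that $P$ has the displayed form and that $M(P)<1/c$. The lowest coefficient of $A$ has modulus at most $M(A)<2$, so after multiplying by a unit we may suppose that $A\in\Z[x]$ and $A(0)=1$. If $2\,\ord\rho\ge\ord u$ at $x=0$, replace $x$ by $x^2$ and rescale $y$ by a power of~$x$. Up to a unit, this produces a small polynomial with $n=0$. Proposition~\ref{nzero} and the list following Proposition~\ref{scale} then give the first identity. Otherwise, rescaling $y$ by $\pm x^{\ord\rho}$ produces a small polynomial with $n\ge1$ and $R(0)=1$. If $Q=0$ we have the second identity. If $Q\ne0$, Propositions \ref{late}, \ref{gaps}, and~\ref{double} show that $k=n$, and Proposition~\ref{equal} gives the third.

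For general $d$, make the substitution $x_i=x^{N^{i-1}}$ and leave $y$ alone. The resulting measures tend to~$M(P)$, as one sees by also setting $y=x^K$ with $K$ very large and applying (\ref{lawton}) twice. They are thus eventually less than~$1/c$. Hence one of the identities~(\ref{three}) holds after substitution for infinitely many~$N$. Once denominators are cleared it involves a fixed finite set of monomials, so it holds before substitution as well. This proves the claim.

In the first two cases $\rho$ is a Laurent polynomial. Then $A$ is a unit by irreducibility, and both roots $y$ have modulus~$1$ over the unit torus, so $M(P)=1$. In the third case
\[ P=\frac{Av^2}{1+w}\,P_0(w,-y/v). \]
The coefficients of $P_0(w,-y/v)$ as a polynomial in~$y$ are coprime, as are those of~$P$. By Gauss's lemma the factor in front is a unit, which is the required form. Since $w$ is nonconstant, the map to $(w,-y/v)$ preserves Haar measure, and $M(P)=M(P_0)$. The numerical value of $M(P_0)$ is given in \cite{Bo1,BM}. \fp

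\section{Illustrations of the Main Result}

It is instructive to locate the known small measures within the proof. Let $\varphi_l=(1-x^l)/(1-x)$. For coprime $0<i<j$, Boyd and Mossinghoff~\cite{BM} consider the polynomials
\[ \varphi_i(x)\,y^2+\varphi_j(x)\,y+x^{j-i}\varphi_i(x). \]
After changing the sign of $y$, these take the form~(\ref{form}) with
\[ w=x^{j-i}, \qquad Q=\frac{x^i-x^{j-i}}{1-x^i}. \]
The pair $(1,2)$ gives $Q=0$ and measure~$1$. The pair $(1,3)$ gives~(\ref{extwo}), and has $k=1$ and $n=2$. Like every pair with $j>2i$, it is kept above the minimum by inequality~(\ref{gamma}) alone. All pairs with $j<2i$ have $k=n$ and $e=-\varepsilon$, so they pass that test. It is Proposition~\ref{equal} that selects from them the pair $(2,3)$, which gives~$P_0$.

Finally, the theorem restricts which explicit formulas can occur. Vandervelde~\cite{Van} showed that for a class of parametrizable polynomials, $\pi m(P)$ is a rational combination of values of~$D$. His theorem does not determine the rational coefficients. Suppose that $P$ is irreducible of degree one or two in some variable, and that $\pi m(P)=qD(\omega)$ with $q>0$. Since $D(\omega)=0.67662\ldots$, Theorem~\ref{main} requires $q>1.056$. Thus $q=\frac32$ occurs, by~(\ref{exthree}), but $q=1$ does not. That value would correspond to $M(P)=1.240\ldots$, so even the conjectured minimality of Lehmer's number $1.17628\ldots$ would not rule it out.

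\end{document}
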